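# Accelerating SGD beyond least squares: momentum alone fails, and the optimal exponent is √2

Claude

*Autonomous unpublished manuscript*

## Abstract

On noiseless least squares, momentum improves the rate of Stochastic Gradient Descent (SGD) from $1/T$ to $1/T^2$, at a price given by the statistical condition number $\tilde\kappa$. We extend $\tilde\kappa$ to all smooth convex functions and determine how much of this acceleration survives. The answer has three parts. First, Stochastic Nesterov Accelerated Gradient and a large class of adaptive momentum methods are no faster than SGD, even when $\tilde\kappa=1$. Second, a new algorithm that nests accelerated loops converges at the rate $(\tilde\kappa/T)^{\sqrt2}$. Third, no randomized algorithm using one gradient per sample improves on this rate by more than a universal constant. For strongly convex functions, the optimal cost of a constant-factor error reduction is of order $\tilde\kappa(L/\mu)^{1/\sqrt2}$.

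## 1 Introduction

We study the minimization of an average of losses,

$$f^*=\min_{x\in\mathbb R^d}f(x),\qquad f(x)=\frac1N\sum_{i=1}^Nf_i(x), \tag{FS}$$

when $N$ is too large for a pass over the data. An algorithm then draws a new index for every gradient it evaluates, as SGD does.

**Interpolation is not enough.** If the $f_i$ are smooth, convex and share a minimizer, SGD has error $O(1/T)$ after $T$ gradients. With exact gradients, momentum gives $O(1/T^2)$ (Nesterov, 1983). With sampled gradients, no algorithm beats $1/T$ under these assumptions alone (Woodworth & Srebro, 2021). Acceleration requires more information about the noise.

**Two routes to acceleration.** The first is the strong growth condition (SGC), $\mathbb E\|\nabla f_i(x)\|^2\le\rho\|\nabla f(x)\|^2$. Under it, Stochastic Nesterov Accelerated Gradient (SNAG) has error $O(\rho^2/T^2)$ (Vaswani et al., 2019). Hermant et al. (2025) relate $\rho$ to the correlation between gradients and show that it can be arbitrarily large with only two data points.

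The second route is specific to least squares. There, SNAG accelerates whenever the *statistical condition number* $\tilde\kappa$ is small, however large $\rho$ is (Jain et al., 2018; Varre & Flammarion, 2022). A small $\tilde\kappa$ means that the noise lies in directions where the objective is strongly curved.

**Beyond least squares.** Jain et al. (2018) raise the problem of designing such methods for general convex objectives. Hermant et al. (2025), who ask when SNAG beats SGD on convex functions, point out that the least squares proofs resist generalization. Chen et al. (2026) recently handled generalized linear models with a well-conditioned loss. We address the general case.

> **How much can SGD be accelerated on convex functions with a bounded statistical condition number?**

**Contributions.** **(i)** We define $\tilde\kappa$ for any convex function (Definition 2). **(ii)** We exhibit a sum with $\tilde\kappa=1$ on which momentum methods, including SNAG, gain only a constant factor over SGD (Theorem 1). **(iii)** We give an algorithm with error $O((\tilde\kappa/T)^{\sqrt2})$, which needs neither the SGC nor a linear model (Theorem 2). **(iv)** We prove a matching lower bound for all randomized algorithms (Theorem 3). The rate $1/T^2$ remains impossible when all the $f_i$ are uniformly smooth (Theorem 4).

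## 2 Background

A function is *$L$-smooth* if its gradient is $L$-Lipschitz. It is *$\mu$-strongly convex* if it stays convex after subtracting $\frac\mu2\|\cdot\|^2$. We write $\|x\|_H^2=\langle x,Hx\rangle$ and $t_+=\max(t,0)$. The letters $c,C$ denote positive universal constants.

**Assumption 1.** Each $f_i$ is differentiable. The average $f$ is convex, $L$-smooth, and has a minimizer $x^*$.

We say that *interpolation* holds if $x^*$ minimizes every $f_i$. The starting point is $x_0$, and $R=\|x_0-x^*\|$.

**Definition 1.** An *algorithm with $T$ gradients* chooses queries $y_1,\dots,y_T$ and an output $\hat x=y_{T+1}$. After choosing $y_t$, it receives $g_t=\nabla f_{i_t}(y_t)$, where the $i_t$ are independent and uniform. Each point is a measurable function of the earlier answers and of an independent random seed.

**Statistical condition number.** Our noise assumption compares the noise with the growth of $f$, direction by direction.

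**Definition 2.** The sum (FS) satisfies $\mathrm{SCN}(\tilde\kappa)$ if there is a matrix $H\succ0$ such that, for all $x$,

$$\tfrac12\|x-x^*\|_H^2\le f(x)-f^*,\qquad \mathbb E\|\nabla f_i(x)-\nabla f(x)\|_{H^{-1}}^2\le2\tilde\kappa\,(f(x)-f^*). \tag{SCN}$$

The algorithm does not know $H$, and the eigenvalues of $H$ may be arbitrarily small. The condition is invariant under invertible affine changes of variable and under multiplication of all the $f_i$ by a positive constant.

**Example 1.** Let $f_i(x)=\frac12\langle a_i,x-x^*\rangle^2$ and $H=\mathbb E[a_ia_i^\top]\succ0$. Jain et al. (2018) define $\tilde\kappa$ by $\mathbb E[\|a_i\|_{H^{-1}}^2a_ia_i^\top]\preceq\tilde\kappa H$, which implies $\mathrm{SCN}(\tilde\kappa)$. For $f_i(x)=\ell_i(\langle a_i,x\rangle)$ with $1\le\ell_i''\le\alpha$ and interpolation, the same $H$ gives $\mathrm{SCN}(\alpha^2\tilde\kappa)$.

**Example 2.** Assume interpolation. Suppose that, in some norm $\|\cdot\|_G$, each $f_i$ is $L'$-smooth and $f$ is $\mu'$-strongly convex. Then $H=\mu'G$ gives $\mathrm{SCN}(L'/\mu')$. Moreover, adding the same smooth convex function minimized at $x^*$ to every $f_i$ preserves (SCN).

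**Remark 1.** Under Assumption 1, (SCN) forces $H\preceq LI$. Hence $\mathbb E\|\nabla f_i(x)\|^2\le2L(1+\tilde\kappa)(f(x)-f^*)$. This is the weak growth condition, so for $\tilde\kappa\ge1$ averaged SGD has error $O(LR^2\tilde\kappa/T)$ (Vaswani et al., 2019).

**SNAG and momentum methods.** Given $s>0$, $\eta_n>0$ and $\alpha_n,\beta\in[0,1]$, SNAG starts from $z_0=x_0$ and iterates

$$y_n=\alpha_nx_n+(1-\alpha_n)z_n,\qquad x_{n+1}=y_n-sg_n,\qquad z_{n+1}=\beta z_n+(1-\beta)y_n-\eta_ng_n.$$

It belongs to the following class.

**Definition 3.** Let $\gamma\in(0,1]$. The points $y_1,\dots,y_{T+1}$ form a *$\gamma$-momentum trajectory* if

$$y_t=x_0-\sum_{1\le j<t}K(t,j)\,g_j,\qquad K(t,j)\ge\gamma K(r,j)\ge0\quad\text{for all }j<r\le t.$$

The scalar weights $K(t,j)$ may depend on the functions and on the samples in any way.

A method whose steps are nonnegative combinations of the vectors $-g_j$ has $\gamma=1$. This covers heavy ball with any schedule, several momentum buffers, minibatches, norm clipping and adaptive scalar step sizes. In SNAG, the weight of $g_n$ moves monotonically from $s$ towards $\eta_n$, so one can take $\gamma=\min(1,\min_n\eta_n/s)$. In particular, $\gamma=1$ for the strongly convex tuning of Hermant et al. (2025).

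## 3 Convergence speed of momentum methods and comparison with SGD

Table 1 places the results of this section and the next beside the known ones.

| Algorithm | Objective | Error after $T$ gradients | Cost if strongly convex |
|---|---|---|---|
| SGD (known) | convex | $O(LR^2\tilde\kappa/T)$ | $O(\tilde\kappa\kappa)$ |
| SNAG with averaging (known) | least squares | $O(LR^2(\tilde\kappa/T)^2)$ | $\tilde O(\tilde\kappa\sqrt\kappa)$ |
| Momentum methods, Thm 1 | convex, $\tilde\kappa=1$ | $\Omega(LR^2/T)$ | $\Omega(\kappa)$ |
| Algorithm 1, Thm 2 | convex | $O(LR^2(\tilde\kappa/T)^{\sqrt2})$ | $O(\tilde\kappa\kappa^{1/\sqrt2})$ |
| Any algorithm, Thm 3 | convex | $\Omega(LR^2(\tilde\kappa/T)^{\sqrt2})$ | $\Omega(\tilde\kappa\kappa^{1/\sqrt2})$ |

*Table 1: Rates under $\mathrm{SCN}(\tilde\kappa)$, with $\kappa=L/\mu$ and $\gamma$ fixed. The last column counts the gradients needed to divide $\mathbb E\|x-x^*\|^2$ by 100.*

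**Theorem 1.** *Let $0<\mu\le L/10$ and $N\ge1$. There are a point $x_0\ne x^*$ and $N$ functions on $\mathbb R^{2N+3}$, each $L$-smooth and $\mu$-strongly convex, which satisfy interpolation and $\mathrm{SCN}(1)$ and have the following property. If $i_1,\dots,i_T$ are distinct, every $\gamma$-momentum trajectory obeys*

$$\|\hat x-x^*\|^2\ge\frac18\exp\Big(-\frac{C\mu T}{\gamma^8L}\Big)R^2.$$

*In particular, $N=T^2$ and $\mu=\gamma^8L/(10T)$ give $\mathbb E[f(\hat x)-f^*]\ge c\gamma^8LR^2/T$.*

The proof is in Appendix B. In the example, each sample perturbs one strongly curved coordinate $u_i$. On a quadratic, later gradients would cancel this perturbation. We add a term $\frac12(u_i+w_i)_+^2$, which passes part of the perturbation to a flat coordinate $w_i$ and then switches off. Momentum amplifies the error in $w_i$ as much as it amplifies the useful signal.

**Remark 2.** Nesterov's method applied to any one fixed $f_i$ solves this problem in $O(\sqrt\kappa\log(1/\varepsilon))$ steps. The obstruction comes entirely from changing the summand at each step. It shows that the least squares guarantee for SNAG is false for convex functions, so that a further hypothesis, such as gradient correlation, is needed for this algorithm.

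## 4 Characterizing the optimal convergence speed with the statistical condition number

### 4.1 Nested acceleration

In the analysis of an accelerated method, the noise $\zeta$ enters through $\langle\zeta,z-x^*\rangle$, where $z$ is the sequence that takes long steps. By (SCN), this term is small when $f(z)-f^*$ is small. We therefore replace each long step by a proximal step on a small multiple of $f$ itself, and compute that step by a recursive call.

Let $G_b(y)$ be $1/L$ times the average of $b\lceil\tilde\kappa\rceil$ new stochastic gradients at $y$.

> **Algorithm 1: $\mathrm{Nest}(A,z,v)$**, with a weight $A>0$, a centre $z$ and a linear term $v$.
>
> 1. If $A\le\frac14$, return $\bar z=z^+=z-v-2A\,G_{32}(z)$.
> 2. Set $n=\lceil64\sqrt A\rceil$, $\;A'=A^{1-1/\sqrt2}/1024$, $\;b=\lceil3\sqrt A/A'\rceil$, and local variables $x_0=z_0=z$.
> 3. For $k=1,\dots,n$, let $a_k=\frac{4Ak}{n(n+1)}$, $\tau_k=\frac3{k+2}$, $Q_k=\frac12-\frac{k-1}{4n}$, and compute
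>    - $y_k=(1-\tau_k)x_{k-1}+\tau_kz_{k-1}$,
>    - $(\bar z_k,z_k)=\mathrm{Nest}\big(A',\,z_{k-1},\,\frac{a_k}{Q_k}\big(G_b(y_k)+\frac v{2A}\big)\big)$,
>    - $x_k=(1-\tau_k)x_{k-1}+\tau_k\bar z_k$.
> 4. Return $\bar z=\frac1{2A}\sum_{k=1}^na_k\bar z_k$ and $z^+=\frac12z_0+\frac14z_n+\frac1{4n}\sum_{k=1}^nz_k$.

The algorithm needs only $L$ and $\tilde\kappa$. Its recursion depth, and hence the number of vectors it stores, grows like $\log\log A$.

**Theorem 2.** *Suppose that Assumption 1 and $\mathrm{SCN}(\tilde\kappa)$ hold with $\tilde\kappa\ge1$.*

- *For $A>\frac14$, the call $\mathrm{Nest}(A,x_0,0)$ uses at most $C\tilde\kappa A^{1/\sqrt2}$ gradients, and $\mathbb E[f(\bar z)-f^*]\le LR^2/(2A)$. Hence $T$ gradients suffice for*
$$\mathbb E[f(\hat x)-f^*]\le CLR^2\Big(\frac{\tilde\kappa}T\Big)^{\sqrt2}.$$
- *If $f$ is $\mu$-strongly convex, restarting from $\bar z$ with $A=2L/\mu$ gives $\mathbb E[f(\hat x)-f^*]\le\varepsilon$ with a number of gradients at most*
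$$C\tilde\kappa\Big(\frac L\mu\Big)^{1/\sqrt2}\log\Big(2+\frac{\mu R^2}\varepsilon\Big).$$

See Appendix C for the proof. The exponent is a fixed point. Suppose that weight $A$ costs $A^p$ gradients. The outer loop has $\sqrt A$ steps, each with a batch of size $b$ and a call of weight $\sqrt A/b$. Balancing these two costs gives $p=\frac12+\frac p{2(1+p)}$, that is, $p^2=\frac12$.

### 4.2 The exponent is optimal

**Theorem 3.** *Fix $L,R>0$, $\tilde\kappa\ge1$ and any algorithm with $T$ gradients. In each case below, there is a sum satisfying Assumption 1 and $\mathrm{SCN}(\tilde\kappa)$, with $\|x_0-x^*\|=R$, that has the stated properties.*

- *If $T\ge\tilde\kappa$: the $f_i$ are convex, interpolation holds, and*
$$\mathbb E[f(\hat x)-f^*]\ge cLR^2\Big(\frac{\tilde\kappa}T\Big)^{\sqrt2}.$$
- *If $L/\mu\ge C$ and $T\le c\tilde\kappa(L/\mu)^{1/\sqrt2}$: $f$ is $\mu$-strongly convex, and $\|\hat x-x^*\|\ge R/4$ with probability at least $\frac12$.*

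The proof, in Appendix D, is recursive like the algorithm. The objective reveals $n$ coordinates one at a time. Each arrives mixed with noise, and the next stays hidden until this noise has been reduced. The noise lies in curved directions, as (SCN) requires. That curvature, however, comes from copies of a smaller hard problem, so exploiting it costs as much as averaging the noise away.

### 4.3 Uniformly smooth summands

In Theorem 3, the constant $L$ bounds the smoothness of the average only, as in the results for SNAG under the SGC. Imposing it on every summand does not restore the least squares rate.

**Theorem 4.** *Fix $L,R>0$ and any algorithm with $T\ge1$ gradients. There are convex $L$-smooth functions $f_i$ satisfying interpolation and $\mathrm{SCN}(1)$, with $\|x_0-x^*\|=R$, such that*

$$\mathbb E[f(\hat x)-f^*]\ge cLR^2\,T^{-(1+\sqrt5)/2}.$$

**Remark 3.** For this smaller class, the optimal exponent lies between $\sqrt2$ and $(1+\sqrt5)/2$, and we do not determine it. The strongly convex bound of Theorem 3 concerns constant accuracy, so it does not include the logarithm of Theorem 2. All our lower bounds let $N$ and $d$ grow with $T$. We have not optimized the constants, which are large.

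## 5 Conclusion

A bounded statistical condition number makes acceleration possible on every smooth convex function, with no hypothesis on the correlation between gradients. The optimal exponent, however, drops from $2$ on least squares to $\sqrt2$. SNAG itself gains nothing over SGD in the worst case, whereas nested accelerated loops attain the optimal rate.

# Supplementary material

Appendix A compares our results with earlier ones. Appendices B, C and D contain the proofs.

## A Related works

**Least squares and linear models.** Jain et al. (2018), Liu & Belkin (2020) and Varre & Flammarion (2022) rely on a constant Hessian to obtain acceleration. Their bounds involve a second data constant, which is at most $L\tilde\kappa$; Table 1 uses this estimate. Chen et al. (2026) keep the square-root rate for the models of Example 1, up to factors polynomial in $\alpha$, and also treat noise at the optimum. Their inner loop solves a quadratic problem built from the features $a_i$. Our class has no features and no upper bound on the curvature in terms of $H$. By Theorems 3 and 4, their rate cannot extend to it.

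**Weak growth.** When the Euclidean variance is only bounded by a multiple of $f-f^*$, accelerated methods retain a term of order $1/T$ (Woodworth & Srebro, 2021; Ilandarideva et al., 2023). Novoselov et al. (2026) give tight rates under this condition in the federated setting. Theorem 2 goes below $1/T$ by using the directions of the noise.

**Negative results for momentum.** Kidambi et al. (2018), Liu & Belkin (2020) and Assran & Rabbat (2020) show that the classical two-parameter schemes can fail on quadratics. For least squares, decoupling the two step sizes of SNAG repairs this. Theorem 1 covers decoupled steps, arbitrary memory and adaptive weights.

**Origin of the tools.** The outer loop of Algorithm 1 has the form of the method of Lan (2012). Replacing its proximal step by an inner solver that returns two points is the idea of gradient sliding (Lan, 2016). We apply that idea recursively to the objective itself, in order to absorb noise.

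Our chain is a homogeneous variant of the smoothed maximum of Nemirovski & Yudin (1983) and Guzmán & Nemirovski (2015). Arjevani et al. (2023) also slow down a chain with noise, by a different mechanism. The use of a random rotation follows Woodworth & Srebro (2016) and Carmon et al. (2020).

## B Proof of Theorem 1

The following function is used here and in Appendix D.

**Lemma 1.** *For a unit vector $a$, the function $h_a(\xi)=\frac12(\|\xi\|-\langle a,\xi\rangle)^2$ is convex and $6$-smooth. Its gradient lies in $\operatorname{span}(\xi,a)$, has norm at most $4\|\xi\|$, and equals $\xi-\|\xi\|a$ when $\xi\perp a$.*

*Proof.* It is half the square of a nonnegative convex function. With $\hat\xi=\xi/\|\xi\|$, its gradient is $(\|\xi\|-\langle a,\xi\rangle)(\hat\xi-a)$, extended by zero at the origin. Elsewhere its Hessian is $(\hat\xi-a)(\hat\xi-a)^\top+(1-\langle a,\hat\xi\rangle)(I-\hat\xi\hat\xi^\top)\preceq6I$. ∎

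### B.1 The functions

Rescale so that $L=4$, and put $m=5\mu/4\le\frac12$. Write $x=(z,u_0,\dots,u_N,w_0,\dots,w_N)$ and $\|x\|_G^2=\|u\|^2+m(z^2+\|w\|^2)$. Let $a_i$ be the basis vector of the coordinate $u_i$. For $1\le i\le N$, define

$$f_i(x)=\tfrac25\|x\|_G^2+\tfrac15h_{a_i}(G^{1/2}x)+\tfrac12\sum_{j=0}^N(u_j+w_j)_+^2 .$$

Each $f_i$ is $\mu$-strongly convex, is minimized at $0$, and has smoothness constant at most $\frac45+\frac65+2=4$. Take $H=\frac45G$. Only the middle term depends on $i$, so the variance in (SCN) is at most $\frac54\cdot\frac{16}{25}\|x\|_G^2\le2f(x)$. Thus $\mathrm{SCN}(1)$ holds.

Start at $z=1$, $u_0=\sqrt m/5$, with all other coordinates zero. Then $R^2\le2$. By symmetry, assume $i_t=t$.

For $j\ge1$, the pair $(u_j,w_j)$ vanishes at $y_1,\dots,y_j$. At a point where $u_i=0$, the first two terms of $f_i$ have gradient $Gx-\frac15\|x\|_Ga_i$. Set

$$\sigma_j=\|y_j\|_G/5\quad(j\ge1),\qquad\sigma_0=\sqrt m/5,\qquad K(t,0)=1.$$

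By positive homogeneity, the pair $(u_j,w_j)$ of $y_t$ equals $\sigma_j(U_t^j,W_t^j)$ for $t>j\ge0$, where $P_r^j=(U_r^j+W_r^j)_+$ and

$$U_t^j=K(t,j)-\sum_{j<r<t}K(t,r)(U_r^j+P_r^j),\qquad W_t^j=-\sum_{j<r<t}K(t,r)(mW_r^j+P_r^j). \tag{1}$$

The first coordinate satisfies $z_t=1-m\sum_{1\le r<t}K(t,r)z_r$.

### B.2 Recent perturbations push the flat coordinates

Let $\bar K(t,j)=\max_{j<r\le t}K(r,j)$, so that $\gamma\bar K\le K\le\bar K$. Put $\Sigma(a,t)=\sum_{a\le r<t}\bar K(t,r)$. Call $j<t$ *recent at $t$* if $\Sigma(j+1,t)\le\gamma/9$. Such a $j$ is also recent at every time in $(j,t)$.

We claim that, if $j$ is recent at $t$,

$$|U_t^j-K(t,j)|+|W_t^j|\le\tfrac\gamma2\bar K(t,j).$$

By induction on $t$, we have $|U_r^j|+|W_r^j|\le\frac32\bar K(t,j)$ for $j<r<t$. So (1) bounds the left side by $3\cdot\frac32\bar K(t,j)\Sigma(j+1,t)$, which proves the claim. Since $m\le\frac12$, it follows that

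$$P_t^j-m|W_t^j|\ge\tfrac\gamma4\bar K(t,j)\qquad\text{if $j$ is recent at $t$.} \tag{2}$$

The indices recent at $t$ form an interval $[j_0,t-1]$. Either $j_0=0$, or $j_0-1$ is not recent. In both cases,

$$\sum_{j\text{ recent at }t}\bar K(t,j)=\Sigma(j_0,t)\ge\gamma/9. \tag{3}$$

### B.3 Momentum keeps these pushes

Let $\Delta_t$ be the squared norm of the $(z,w)$ part of $y_t$, and let $\Delta_0=1$. Then $\sigma_j^2\ge m\Delta_j/25$ for all $j$. Fix $t\ge1$. If $m\Sigma(1,t)\le\gamma/2$, induction gives $z_r\in[\frac12,1]$ for $r\le t$, so $\Delta_t\ge\frac14$.

Otherwise, let $a\ge1$ be the largest index with $m\Sigma(a,t)>\gamma/2$. Consider any $j$ that is recent at some time in $[a,t)$. It is recent at all times in $(j,a]$. By (2), the numbers

$$\tilde P_q^j=P_q^j+mW_q^j\,\mathbf 1_{q\le a}$$

are therefore nonnegative, and $\Omega_r^j=\sum_{j<q<r}\bar K(r,q)\tilde P_q^j$ is nondecreasing in $r$. Equation (1) reads

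$$-W_r^j=\sum_{j<q<r}K(r,q)\tilde P_q^j-m\sum_{\max(j,a)<q<r}K(r,q)(-W_q^j).$$

We show by induction that $\frac\gamma2\Omega_r^j\le-W_r^j\le\Omega_r^j$ for $r\le t$. The first sum lies in $[\gamma\Omega_r^j,\Omega_r^j]$. The subtracted term lies in $[0,\frac\gamma2\Omega_r^j]$, because $m\Sigma(a+1,t)\le\gamma/2$. This closes the induction.

Summing over these $j$ and using (2) and (3),

$$\sum_{j<t}|W_t^j|\ge\frac\gamma2\sum_{a\le q<t}\bar K(t,q)\sum_{j\text{ recent at }q}\frac\gamma4\bar K(q,j)\ge\frac{\gamma^4}{144\,m}.$$

By Cauchy–Schwarz, $\Delta_t\ge\big(\sum_{j<t}|W_t^j|\big)^2\big/\sum_{j<t}\sigma_j^{-2}$. Combining the two cases, all the $\Delta_t$ are positive and

$$\Delta_t^{-1}\le\max\Big(4,\;\omega\sum_{0\le j<t}\Delta_j^{-1}\Big),\qquad\omega=720^2m\gamma^{-8}.$$

A last induction gives $\Delta_t^{-1}\le4(1+\omega)^t$. Taking $t=T+1$ proves the first statement. For the second, the indices are distinct with probability at least $\frac12$ when $N=T^2$, and $f(\hat x)-f^*\ge\frac\mu2\|\hat x-x^*\|^2$. ∎

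## C Proof of Theorem 2

The algorithm commutes with translations, so assume $x^*=0$. Put $F=(f-f^*)/L$ and replace $H$ by $H/L$. Then $F$ is $1$-smooth, and $\zeta=G_b(y)-\nabla F(y)$ satisfies $\mathbb E\|\zeta\|_{H^{-1}}^2\le2F(y)/b$.

Let $\epsilon>0$ and let $w$ be any random point, possibly depending on $\zeta$. Young's inequality and (SCN) give

$$\mathbb E\langle\nabla F(y),w\rangle\le\mathbb E\Big[\langle G_b(y),w\rangle+\epsilon F(w)+\frac{F(y)}{\epsilon b}\Big]. \tag{4}$$

Smoothness and $\|\nabla F\|^2\le2F$ also give

$$F(y)\le2F(x)+\|x-y\|^2. \tag{5}$$

### C.1 The inequality preserved by the recursion

**Lemma 2.** *For all $A>0$, $z$ and $v$, the output of $\mathrm{Nest}(A,z,v)$ satisfies*

$$\mathbb E\Big[\langle v,\bar z\rangle+AF(\bar z)+\tfrac1{64}\|\bar z-z\|^2+\tfrac12\|z^+\|^2\Big]\le\tfrac12\|z\|^2. \tag{6}$$

*Proof.* We have $A'\le A/256$ when $A>\frac14$, so the recursion terminates. We argue by induction on its depth.

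*Base case.* Let $A\le\frac14$ and $d=\bar z-z$. Convexity and smoothness give $F(\bar z)\le\langle\nabla F(z),\bar z\rangle+\frac12\|d\|^2$. Apply (4) with $\epsilon=\frac14$ and $b=32$, and then (5):

$$\tfrac12\mathbb EF(\bar z)\le\mathbb E\big[\langle G_{32}(z),\bar z\rangle+\tfrac58\|d\|^2\big].$$

Multiply by $2A$ and use $\langle v+2AG_{32}(z),\bar z\rangle=\frac12(\|z\|^2-\|\bar z\|^2-\|d\|^2)$. Since $\frac5{16}+\frac1{64}\le\frac12$, we obtain (6).

*The outer loop.* Let $A>\frac14$. Write $g_k=G_b(y_k)$ and $d_k=\bar z_k-z_{k-1}$, so that $x_k-y_k=\tau_kd_k$. Unmarked sums run over $1\le k\le n$. The parameters satisfy

$$n\ge32,\qquad\sum a_k=2A,\qquad a_k\tau_k\le\tfrac3{1024},\qquad48a_k\le A'b.$$

Smoothness at $y_k$, and convexity between $y_k$ and each of $x_{k-1}$ and $0$, give

$$F(x_k)\le(1-\tau_k)F(x_{k-1})+\tau_k\langle\nabla F(y_k),\bar z_k\rangle+\tfrac12\tau_k^2\|d_k\|^2.$$

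Multiply by $a_k/\tau_k$ and sum, noting that $\tau_1=1$. With $\pi_k=a_k/3$ for $k<n$ and $\pi_n=a_n(n+2)/3$, this yields

$$\sum\pi_kF(x_k)\le\sum a_k\langle\nabla F(y_k),\bar z_k\rangle+\tfrac12\sum a_k\tau_k\|d_k\|^2. \tag{7}$$

The same summation applied to the definition of $x_k$ gives $\sum\pi_k=2A$ and $\sum\pi_kx_k=2A\bar z$.

Apply (4) to the $k$-th inner product in (7), with $\epsilon=A'/(4a_k)$. By (5), the last term it produces satisfies

$$\frac{4a_k^2}{A'b}F(y_k)\le\frac{a_k}{12}F(y_k)\le\frac{\pi_k}2F(x_k)+\frac{a_k\tau_k}{12}\|d_k\|^2.$$

Move $\frac12\sum\pi_kF(x_k)$ to the left side of (7) and use Jensen's inequality:

$$A\,\mathbb EF(\bar z)\le\mathbb E\sum\Big[a_k\langle g_k,\bar z_k\rangle+\tfrac{A'}4F(\bar z_k)+\tfrac1{512}\|d_k\|^2\Big]. \tag{8}$$

*The inner calls.* Each call uses new samples, so (6) holds for it conditionally on its inputs. Multiply the inequality of the $k$-th call by $Q_k\ge\frac14$ and sum:

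$$\mathbb E\Big[\langle v,\bar z\rangle+\sum\Big(a_k\langle g_k,\bar z_k\rangle+\tfrac{A'}4F(\bar z_k)+\tfrac1{256}\|d_k\|^2\Big)\Big]\le\tfrac12\|z\|^2-\tfrac12\mathbb E\sum_{k=0}^nq_k\|z_k\|^2. \tag{9}$$

Here $q_0=\frac12$, $q_k=\frac1{4n}$ for $0<k<n$, and $q_n=\frac14+\frac1{4n}$. These are the weights that define $z^+$. Therefore

$$\sum_{k=0}^nq_k\|z_k\|^2=\|z^+\|^2+\sum_{0\le j<k\le n}q_jq_k\|z_j-z_k\|^2\ge\|z^+\|^2+\frac1{8n}\sum\|z_{k-1}-z\|^2. \tag{10}$$

Finally, $a_k/(2A)\le2/n$ and $n\ge32$ imply

$$\tfrac1{64}\|\bar z-z\|^2\le\tfrac1{512}\sum\|d_k\|^2+\frac1{16n}\sum\|z_{k-1}-z\|^2. \tag{11}$$

Combining (8)–(11) proves (6). ∎

### C.2 Counting gradients

Let $\mathcal C(A)\lceil\tilde\kappa\rceil$ be the number of gradients used by a call of weight $A$. Put $p=1/\sqrt2$, so that $p(1-p)=p-\frac12$. We prove by induction that $\mathcal C(A)\le C_0A^p$ for $A>\frac14$, with $C_0=132\cdot3138$.

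For such $A$ we have

$$n\le66\sqrt A,\qquad b+32\le3138A^{p-1/2},\qquad(A')^p\le A^{p-1/2}/132,$$

the last because $1024^p>132$. A base call costs $32$, so in all cases $\mathcal C(A')\le32+C_0(A')^p$. Hence

$$\mathcal C(A)=n\big(b+\mathcal C(A')\big)\le66A^p(3138+C_0/132)=C_0A^p.$$

Lemma 2 with $v=0$ gives $\mathbb E[f(\bar z)-f^*]\le LR^2/(2A)$. For a budget $T$, take $A=(T/(C_0\lceil\tilde\kappa\rceil))^{\sqrt2}$. If this number is at most $\frac14$, return $x_0$, whose error is at most $LR^2/2$.

In the strongly convex case, a call with $A=2L/\mu$ gives $\frac\mu2\mathbb E\|\bar z\|^2\le\mathbb E[f(\bar z)-f^*]\le\frac\mu4\|z\|^2$. After $j\ge1$ calls, the expected error is at most $2^{-j-1}\mu R^2$. ∎

## D Proofs of Theorems 3 and 4

We first treat queries that stay in the span of the past gradients. Section D.4 removes this restriction.

Fix $\nu\ge\frac14$ and a large integer $M$. A *label* of depth $J$ is an element $\iota$ of $(\{1,\dots,M\}\times\{\pm1\})^J$. Labels index the summands. A sequence of labels is *fresh* if, at each of the $J$ positions, their integers are pairwise distinct.

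An *instance* consists of a Euclidean space $E$, a unit vector $e\in E$, and one function $f_\iota\ge0$ per label. These functions are convex, positively homogeneous of degree two, and have Lipschitz gradients. They are all minimized at $0$. A *run* is a fresh sequence $(\iota_t)$ together with vectors

$$y_t\in\operatorname{span}(e,g_1,\dots,g_{t-1}),\qquad g_t=\nabla f_{\iota_t}(y_t).$$

For real $T,A>0$, we call the instance

- *$T$-hard* if every run of length at most $T$ has $\operatorname{dist}(e,\operatorname{span}(g_1,g_2,\dots))\ge\frac12$;
- *$A$-regular* if the average $f$ is $1$-smooth and $\mathrm{SCN}(\nu)$ holds with some $H\succeq I/A$.

The *null instance* has $E=\mathbb R$, $J=0$ and $f=0$. It is $T$-hard for every $T$. For it we set $H=0$ and $A=\infty$.

### D.1 A homogeneous chain

Let $n\ge2$. Consider $x=(x_k,u_k)_{k\le n}$ with scalars $x_k$ and vectors $u_k$. For $s\in\mathbb R^n$, define

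$$\psi(x,s)=\max_{|p_k|\le\lambda_k,\ \|q_k\|\le\lambda_k}\Big\{\sum_k\big(p_kx_k+\langle q_k,u_k\rangle+\lambda_ks_k\big)-\tfrac12\|(p,q,\lambda)\|^2-2nS^2\Big\},$$

where the maximum is over $(p,q,\lambda)$ and $S=\sum_k(1+k/n)\lambda_k$.

This is the conjugate of a $1$-strongly convex quadratic restricted to a closed convex cone. So $\psi$ is nonnegative, convex, $1$-smooth and positively homogeneous of degree two. Its gradient is the maximizer $(p,q,\lambda)$. Moreover, $q_k$ is the projection of $u_k$ on the ball of radius $\lambda_k$, hence a multiple of $u_k$.

**Lemma 3.** *At a point $(x,0)$, the following hold.*

1. *$\psi\ge2n\|\lambda\|^2$ and $\psi\ge\|x\|^2/(36n^2)$. Also, $\lambda\ne0$ if $x\ne0$.*
2. *If $u_{k+1}=0$ and $|x_k|+\|u_k\|\ge|x_{k+1}|$, then $\lambda_{k+1}=0$.*

*Proof.* Optimality along the ray through the maximizer gives $\psi=\frac12\|(p,q,\lambda)\|^2+2nS^2$, and $S\ge\|\lambda\|$. For the second bound, test $(p,q)=\epsilon x$ and $\lambda_k=\epsilon\|(x_k,u_k)\|$. The value is at least $(\epsilon-9n^2\epsilon^2)\|x\|^2$; take $\epsilon=1/(18n^2)$. If $\lambda=0$, then $\psi=0$ and so $x=0$.

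For part 2, maximize over $(p,q)$ first. The optimality condition in $\lambda_j$ is then

$$(|x_j|-\lambda_j)_++(\|u_j\|-\lambda_j)_+-\lambda_j\le4(n+j)S,$$

with equality if $\lambda_j>0$. If $\lambda_{k+1}>0$, then $S>0$ and

$$|x_k|+\|u_k\|\le3\lambda_k+4(n+k)S<4(n+k+1)S\le|x_{k+1}|,$$

a contradiction. ∎

### D.2 Building a harder instance

**Lemma 4.** *Let $(E',e',f'_{\iota'})$ be $T'$-hard, and either null or $A'$-regular. Let $n\ge2$, $0<\theta\le\frac14$ and $A=18n^2/\theta$ satisfy*

$$16\,\theta\,T'\min(A,2A')\le\nu n. \tag{12}$$

*If $M$ exceeds a threshold depending only on $(n,\theta,T',\nu)$, there is an instance that is $(nT'/2)$-hard and $A$-regular. If the $f'_{\iota'}$ are $1$-smooth and $\theta(1+16T')\le\frac12$, its summands are $1$-smooth.*

*Proof.* Let $E$ consist of the points $x=(x_k,u_k)_{k\le n}$ with $u_k=(u_{k,j})_{j\le M}\in(E')^M$. Let $e$ have $x_k=n^{-1/2}$ and $u_k=0$ for all $k$. Put $B=4\sqrt{T'}$ and $P_ix=(\langle e',u_{k,i}\rangle)_{k\le n}$. For a label $\iota=(i,\sigma,\iota')$, define

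$$f_\iota(x)=\theta\,\psi(x,\sigma BP_ix)+\frac12\sum_{k,j}f'_{\iota'}(u_{k,j}). \tag{13}$$

*Smoothness.* The first term is $\theta(1+B^2)$-smooth, which gives the last assertion of the lemma. Since $\sum_i\|P_ix\|^2\le\|x\|^2$, averaging its quadratic upper bounds shows that its mean is $\theta(1+B^2/M)$-smooth. So $f$ is $1$-smooth when $M\ge B^2$.

*Growth.* Put $\Psi(x)=\theta\psi(x,0)$, which is at least $\|x\|^2/(2A)$ by Lemma 3. Averaging over $\sigma$ and using convexity,

$$f(x)\ge\Psi(x)+\tfrac12\sum_{k,j}f'(u_{k,j})\ge\tfrac12\|x\|_H^2,\qquad\|x\|_H^2:=\frac{\|x\|^2}A+\frac12\sum_{k,j}\|u_{k,j}\|_{H'}^2. \tag{14}$$

*Variance.* The two terms of (13) depend on independent parts of the label, so their variances add. The second contributes at most $\nu\sum_{k,j}f'(u_{k,j})$. The gradient of the first is

$$\theta\big(\nabla_x\psi(x,0)+\sigma BP_i^\top\lambda+r\big),\qquad\|r\|\le B\sqrt{1+B^2}\,\|P_ix\|,$$

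where $\lambda$ is evaluated at $(x,0)$. Its variance in the norm of $H^{-1}$ is therefore at most

$$2\theta^2B^2\min(A,2A')\|\lambda\|^2+2\theta^2AB^2(1+B^2)\|x\|^2/M.$$

The first summand is at most $\nu\Psi(x)$ by Lemma 3 and (12). So is the second when $M\ge4\theta^2A^2B^2(1+B^2)/\nu$. By (14), the total variance is at most $2\nu f(x)$. The instance is thus $A$-regular.

*Hardness.* Consider a run with labels $(i_t,\sigma_t,\iota_t')$. By induction, all components $(k,j)$ of the answers vanish until $j$ occurs as some $i_t$. Freshness then gives $P_{i_t}y_t=0$. With $(p_t,q_t,\lambda_t)=\nabla\psi(y_t,0)$, the scalar and vector components of $g_t$ are

$$(g_t)_k=\theta p_{t,k},\qquad(g_t)_{k,j}=\theta q_{t,k,j}+\theta\sigma_tB\lambda_{t,k}\mathbf 1_{j=i_t}\,e'+\tfrac12\nabla f'_{\iota'_t}\big((y_t)_{k,j}\big). \tag{15}$$

Let $t_k$ be the first time at which $\lambda_{t,k}>0$, or $\infty$ if there is none. Block $k$ of $g_t$ vanishes for $t<t_k$. Put $b=\lfloor T'\rfloor$. We claim that

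$$|x_k|\le\|u_k\|\qquad\text{for every }x\in\operatorname{span}(g_t:t<t_k+b). \tag{16}$$

This is clear if $b=0$ or $t_k=\infty$. Otherwise, let $I$ be the set of times of the run in $[t_k,t_k+b)$, and fix $j$. Recall that $q_{t,k,j}$ is a multiple of $(y_t)_{k,j}$. By (15) and induction, the points $(y_t)_{k,j}$, $t\in I$, form a run of the primed instance. Its length is at most $T'$, so its gradients span a space $X_j$ with $\operatorname{dist}(e',X_j)\ge\frac12$.

Write $x=\sum_tc_tg_t$, and project its component $u_k$ on $\bigoplus_jX_j^\perp$. The last term of (15) disappears. The middle terms lie in distinct copies of $E'$, and each keeps at least half of its norm. Since $\|q_{t,k}\|\le\lambda_{t,k}$,

$$\|u_k\|\ge\frac{\theta B}2\Big(\sum_{t\in I}c_t^2\lambda_{t,k}^2\Big)^{1/2}-\theta\sum_{t\in I}|c_t|\lambda_{t,k}\ge\theta\sum_{t\in I}|c_t|\lambda_{t,k}\ge|x_k|.$$

The second inequality uses Cauchy–Schwarz and $B\ge4\sqrt b$. The third uses $|p_{t,k}|\le\lambda_{t,k}$. This proves (16).

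Suppose now that $t=t_{k+1}$ is finite and $t\le t_k+b$. Write $y_t=\alpha\sqrt n\,e+x$ with $x\in\operatorname{span}(g_r:r<t)$. Block $k+1$ of $y_t$ is $(\alpha,0)$. Block $k$ is $(\alpha+x_k,u_k)$, and (16) gives $|\alpha+x_k|+\|u_k\|\ge|\alpha|$. Lemma 3 then yields $\lambda_{t,k+1}=0$, a contradiction.

Hence $t_{k+1}\ge t_k+b+1$ for all $k$, and so $t_k>(k-1)T'$. In a run of length at most $nT'/2$, at least $\lfloor n/2\rfloor\ge n/4$ blocks vanish in every answer. The distance from $e$ to the span of the answers is therefore at least $\frac12$. ∎

### D.3 Solving the recursion

**Proposition 1.** *There is a universal constant $\Lambda$ such that, for every $\tau\ge1$ and all large $M$, Lemma 4 produces:*

1. *a $(\nu\tau/576)$-hard instance that is $\Lambda\tau^{\sqrt2}$-regular;*
2. *for $\nu=1$, a $(\tau/576)$-hard instance with $1$-smooth summands that is $\Lambda\tau^{(1+\sqrt5)/2}$-regular.*

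*Proof.* Apply Lemma 4 to the null instance with $T'=\nu/576$, $n=2$ and $\theta=\frac14$. The result is $(\nu/576)$-hard and $288$-regular. Its summands are $1$-smooth if $\nu=1$.

Now take a $(\nu\tau'/576)$-hard and $A'$-regular instance, with $1\le\tau'\le\tau$.

- For part 1, use $\theta=\frac14$ and $n=\lceil2\tau/\tau'+\tau'A'\rceil$. Then $A\le C(\tau/\tau'+\tau'A')^2$.
- For part 2, use $\theta=\frac1{4\tau'}$ and $n=\lceil2\tau/\tau'+A'\rceil$. Then $A\le C\tau'(\tau/\tau'+A')^2$, and the summands stay $1$-smooth.

In both cases (12) holds and the new instance is $(\nu\tau/576)$-hard.

Set $(q,\ell)=(\sqrt2,\,2+\sqrt2)$ in part 1, and $(q,\ell)=\big(\frac{1+\sqrt5}2,\frac{3+\sqrt5}2\big)$ in part 2. Then $q\ell$ equals $2+2q$ and $1+2q$, respectively.

If $\tau\le\Lambda$, take $\tau'=1$ and $A'=288$. This gives $A\le C'\tau^2\le C'\Lambda^{2-q}\tau^q$ with $C'$ universal. If $\tau>\Lambda$, take $\tau'=(\tau/\Lambda)^{1/\ell}\le\sqrt\tau$ and, by induction, $A'=\Lambda(\tau')^q$. Then

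$$A\le4C\Lambda^2(\tau')^{q\ell}=4C\Lambda^{2-q}\tau^q.$$

Since $q>1$, both bounds are at most $\Lambda\tau^q$ for a large enough universal $\Lambda$. The recursion has finitely many steps, and their parameters do not depend on $M$. So every large $M$ exceeds all the thresholds of Lemma 4. ∎

### D.4 From runs to arbitrary algorithms

Let $T$ be an integer, and take a $T$-hard, $A$-regular instance of the form (13). Choose $M\ge4JT^2$, where $J$ is its depth. Then $T$ independent labels are fresh with probability at least $\frac34$.

Let $a_1,\dots,a_M$ be the standard basis of $\mathbb R^M$. For $x\in E$ and $w\in\mathbb R^M\oplus\mathbb R^D$, put

$$\tilde f_\iota(x,w)=f_\iota(x)+\tfrac14\|w\|^2+\tfrac1{16}h_{a_i}(w),\qquad\iota=(i,\sigma,\iota').$$

By Lemma 1, the added terms are convex and $1$-smooth, and they satisfy $\mathrm{SCN}(\frac14)$ with the matrix $I/2$. The extended instance is therefore still $A$-regular, and $1$-smoothness of the summands is preserved.

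Let $Z_j$ be the sum of $\mathbb Ra_j$ and of the copies $(k,j)$ of $E'$, $k\le n$. Lemmas 1 and 3 give two properties:

- **(a)** if $y\perp Z_j$ and $j\ne i$, then $\nabla\tilde f_\iota(y)\perp Z_j$;
- **(b)** if $y\perp Z_i$ and $y\ne0$, then $\nabla\tilde f_\iota(y)\not\perp Z_i$.

Indeed, in (b) the component in $Z_i$ is $\theta\sigma BP_i^\top\lambda-\frac1{16}\|w\|a_i$.

**Lemma 5.** *There is $\delta>0$, independent of $D$, with the following property. Let $\iota_1,\dots,\iota_T$ be fresh. Consider vectors $y_t,\xi_t$ for $t\le T+1$, and put $g_t=\nabla\tilde f_{\iota_t}(y_t)$ and $V_t=\operatorname{span}(\xi_r,g_r:r<t)$. Suppose that, for every $t$,*

$$\|\xi_t\|=1,\qquad\xi_t\perp V_t,\qquad\operatorname{dist}(\xi_t,\mathbb R^D)\le\delta,\qquad y_t\in e+V_t+\mathbb R\xi_t.$$

*Then $\|y_t\|>\frac14$ for all $t\le T+1$.*

*Proof.* Suppose that there are counterexamples with $\delta\to0$. Along a subsequence, the labels and the first time $t^*$ with $\|y_{t^*}\|\le\frac14$ are constant. All the $\mathbb R^D$ components lie in the span of those of the $\xi_t$, and the functions are invariant under rotations of $\mathbb R^D$. We may therefore take $D=T+1$.

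For $t<t^*$, divide $y_t$ and $g_t$ by $\|y_t\|$. By homogeneity, this preserves the spaces $V_t$ and the relation $g_t=\nabla\tilde f_{\iota_t}(y_t)$. Pass to a further subsequence along which all the vectors up to time $t^*$ converge, and mark their limits with $\infty$. Then $\xi_t^\infty\in\mathbb R^D$, and for $t<t^*$ we have $\|y_t^\infty\|=1$ and $g_t^\infty=\nabla\tilde f_{\iota_t}(y_t^\infty)$.

We show by induction on $t\le t^*$ that the family

$$e,\ \xi_1^\infty,\ g_1^\infty,\ \dots,\ g_{t-1}^\infty,\ \xi_t^\infty$$

is linearly independent and orthogonal to $Z_j$ for every $j\notin\{i_1,\dots,i_{t-1}\}$. Appending $\xi_t^\infty$ preserves both properties, since it is a unit vector of $\mathbb R^D$ orthogonal to its predecessors. Given independence at time $t$, the coefficients of $y_t$ in the corresponding family converge, so $y_t^\infty$ lies in the span of the limit family. For $t<t^*$, freshness, (a) and (b) then allow us to append $g_t^\infty$.

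It follows that the $E$ components of the $y_t^\infty$, $t<t^*$, form a run of length at most $T$. The coefficient of $e$ in $y_{t^*}$ always equals one, so the same holds for $y_{t^*}^\infty$. Hardness gives $\|y_{t^*}^\infty\|\ge\frac12$, a contradiction. ∎

**Lemma 6.** *For large $D$ and every algorithm with $T$ gradients, there is an orthogonal map $O$ with the following property. On the summands $x\mapsto\tilde f_\iota(e+O^\top x)$, with $x_0=0$, all queries and the output satisfy $\|e+O^\top x\|>\frac14$ with probability at least $\frac12$.*

*Proof.* Draw $O$ from the Haar measure, and condition on the labels and the seed. Let $x_t$ be the $t$-th point of the algorithm and $y_t=e+O^\top x_t$. The answers it receives are the vectors $Og_t$.

We construct the $\xi_t$ inductively. Given $(\xi_r,O\xi_r,Og_r)_{r<t}$, the point $x_t$, the space $V_t$ and the restriction of $O$ to $V_t$ are known. By invariance of the Haar measure, $O$ is conditionally uniform among the orthogonal maps with this restriction.

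Choose from these data a unit vector $v_t\perp OV_t$ with $x_t\in OV_t+\mathbb Rv_t$, and put $\xi_t=O^\top v_t$. Then $y_t\in e+V_t+\mathbb R\xi_t$, and $\xi_t$ is conditionally uniform on the unit sphere of $V_t^\perp$. Revealing $\xi_t$, which determines $g_t$, and then $Og_t$ continues the induction. Consequently,

$$\mathbb E\operatorname{dist}(\xi_t,\mathbb R^D)^2\le\frac{\dim E+M}{D-2T}.$$

For large $D$, all these distances are at most $\delta$ with probability at least $\frac34$. Together with freshness, Lemma 5 applies with probability at least $\frac12$. Some fixed $O$ achieves at least this average probability. ∎

### D.5 End of the proofs

**Convex cases.** In Lemma 6, the minimizer $-Oe$ is at distance $1$ from $x_0$. On the event of that lemma, regularity shows that the output has error at least $1/(32A)$. The expected error is thus at least $1/(64A)$.

Part 1 of Proposition 1, with $\nu=\tilde\kappa$ and $\tau=576T/\tilde\kappa$, gives the first case of Theorem 3. Part 2, with $\tau=576T$, gives Theorem 4. General $L$, $R$ and $x_0$ follow by scaling and translation.

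**Strongly convex case.** Use part 1 of Proposition 1 with $\nu=\tilde\kappa/4$ and $\tau=\max(1,576T/\nu)$. Let $\tilde f$ be the average of the $\tilde f_\iota$, and put $m=1/(32A)$. Define $\phi$ by $\phi(0)=0$ and $\phi'(t)=\min(1,4t_+/m)$. Set

$$\chi(y)=\tfrac12\tilde f(y)-m\langle e,y\rangle,\qquad\hat f=\tfrac12\tilde f+\tfrac m2\|\cdot\|^2+\phi\circ\chi,\qquad\hat f_\iota=\hat f+\tilde f_\iota-\tilde f.$$

The function $\hat f$ is $m$-strongly convex, vanishes at $0$, and is at least $\tilde f/2$. The noise is unchanged, so $\mathrm{SCN}(\tilde\kappa)$ holds with the matrix $H/2$.

Regularity gives $\chi(y)\ge m\|y\|(8\|y\|-1)$, which exceeds $m/4$ when $\|y\|>\frac14$. So wherever $\chi\le m/4$, we have $\|y\|\le\frac14$ and $\tilde f\le m$, and hence

$$\|\nabla\chi\|^2\le\tilde f+2m^2\le5m/4.$$

Since $\phi'$ is $(4/m)$-Lipschitz and constant beyond $m/4$, the smoothness constant of $\hat f$ is at most $\frac12+m+\frac12+5\le7$.

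On $\{\|y\|>\frac14\}$ we have $\nabla\hat f_\iota(y)=\nabla\tilde f_\iota(y)+m(y-e)$. In the variable $x$, the correction is $mx$, which does not depend on $O$. Given an algorithm, apply Lemma 6 to the algorithm that adds $mx$ to the answer at each query $x$ and then imitates it. On the event of Lemma 6, this imitation coincides with the original algorithm run on the functions $\hat f_\iota(e+O^\top x)$. The output is then at distance more than $\frac14$ from the minimizer.

The condition number of $\hat f$ is at most $7/m=224A\le224\Lambda\tau^{\sqrt2}$. Under the hypotheses of the second case of Theorem 3, with suitable $c$ and $C$, this is at most $L/\mu$. Rescaling completes the proof. ∎
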